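\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\renewcommand{\th}{\theta}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[The blowup surface for 2-D quasilinear wave equations]{The local lifespan and the blowup surface for general 2-D quasilinear wave equations with small initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
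For the 2-D equation $\sum g_{ij}(u,\na u)\p_{ij}u=0$ with data of size $\ve$ and without the null condition, Ding, Witt and Yin found the first blowup time under a nondegeneracy condition on the data. We continue the solution past that time and find the time $\T_\ve(x)$ at which it ends at each point $x$. For all nonzero smooth compactly supported data, $\ve^2\T_\ve(\ve^{-2}\bar x)=\T_0(\bar x)+O(\ve)$ locally uniformly in $\bar x\in\R^2$, where $\T_0$ is given explicitly by the radiation field. In this range the surface $t=\T_\ve(x)$ consists of points of geometric blowup and of their Cauchy horizon. No nondegeneracy, convexity or symmetry is assumed. The proof uses a contact transformation, after which energy estimates hold up to the singularities without loss of derivatives.
\end{abstract}

\maketitle

\section{Introduction and main results}

We ask how long, at each point of the plane, the classical solution of
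\begin{equation}\label{eq}
\mathcal N(u)\equiv\sum_{i,j=0}^2g_{ij}(u,\na u)\p_{ij}u=0,\qquad (u,\p_tu)|_{t=0}=\ve(\vp_0,\vp_1)
\end{equation}
exists. Here $x_0=t$, $\na=(\p_0,\p_1,\p_2)$, and $\vp_0,\vp_1\in C_0^\infty(B(0,M))$ are not both zero. The coefficients are smooth and symmetric, and
\[
g_{ij}=c_{ij}+d_{ij}u+\sum_ke_{ij}^k\p_ku+O(|u|^2+|\na u|^2),\qquad \sum c_{ij}\p_{ij}=\Box=\p_t^2-\Delta .
\]
Write $x=r\omega$, $\omega=(\cos\th,\sin\th)$, $q=t-r$, $\nu=(1,-\omega)$, and
\[
a(\th)=\sum d_{ij}\nu_i\nu_j,\qquad \beta(\th)=\sum e_{ij}^k\nu_i\nu_j\nu_k .
\]
We assume that the null condition fails, that is, $\beta\not\equiv0$. The $d_{ij}$ are arbitrary.

With $\mathcal R$ the Radon transform, the radiation field of the data is
\[
F(q,\th)=\frac1{2\sqrt2\,\pi}\int_{-q}^\infty\frac{\mathcal R\vp_1(s,\omega)-\p_s\mathcal R\vp_0(s,\omega)}{\sqrt{s+q}}\,ds .
\]
Put $F_1=-a\,\p_qF$ and $F_2=-\beta\,\p_q^2F$, evaluated at $(z,\th)$, and
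\[
G_0(z,\th)=\frac1{F_1}\ln\Bigl(1+\frac{F_1}{F_2}\Bigr)\quad\text{if } F_2>0,\ F_1+F_2>0 .
\]
This is read as $1/F_2$ if $F_1=0$, and $G_0=+\infty$ at all other points. These are the functions of \cite{DWY}, with $z=-\sigma$. Define
\[
\tau_*(z,\th)=\inf_{z'\le z}G_0(z',\th),\qquad \tau_*(\th)=\inf_zG_0(z,\th),\qquad\tau_0=\inf_\th\tau_*(\th),
\]
\begin{equation}\label{T0}
\T_0(\bar x)=\inf_\th\bigl\{\tau_*(\th)^2+|\bar x-\tau_*(\th)^2\omega|\bigr\},\qquad\bar x\in\R^2 .
\end{equation}
By Lemma~\ref{profile} below, $\tau_0>0$, and $\tau_*(\th)$ is finite for all but finitely many $\th$.

Next we define the local lifespan. Fix $\delta_0>0$ so small that, for $|u|+|\na u|<\delta_0$, the symbol $g$ is Lorentzian, $t$ is a time function, curves of speed at most $1/2$ are timelike, and causal curves have speed at most $2$. A \emph{development} is a smooth solution of \eqref{eq} with $|u|+|\na u|<\delta_0$ on a relatively open set $D\subset[0,\infty)\times\R^2$ containing $\{t=0\}$, such that every past-inextendible causal curve in $D$ reaches $t=0$. Then the causal past $J^-(P)$ of each $P\in D$ is compact, and $D=\{0\le t<\T(x)\}$, where $\T$ is $2$-Lipschitz or identically infinite.

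Two globally hyperbolic developments agree on the intersection of their domains if that intersection is connected \cite[\S4.2]{ERS}, which is always so here. Hence there is a largest development $u$, with domain
\[
\Omega=\{0\le t<\T_\ve(x)\}.
\]
We call $\T_\ve(x)$ the \emph{local lifespan}, and write $\p\Omega$ for its graph. For $P=(t_P,x_P)\in\p\Omega$ let $I^-(P)=\bigcup_{t<t_P}J^-(t,x_P)$. We call $P$ \emph{singular} if $|\na^2u|\to\infty$ at $P$, and \emph{regular} if $u$ extends to a $C^\infty$ function near $P$. The usual lifespan is denoted by $T_\ve$.

\begin{theorem}[Main Theorem]\label{main}
For every $b>0$ there are $\ve_0,C>0$ such that the following holds for $0<\ve<\ve_0$ and $|x|\le b\ve^{-2}$.

\textup{(i)} The local lifespan satisfies
\[
\bigl|\ve^2\T_\ve(x)-\T_0(\ve^2x)\bigr|\le C\ve .
\]

\textup{(ii)} $|u|+|\na u|\le C\ve$ for $0\le t<\T_\ve(x)$, and
\[
|\na^2u(t,x)|\le\frac C{\T_\ve(x)-t}\qquad\text{for }T_\ve/2\le t<\T_\ve(x).
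\]

\textup{(iii)} The point $P=(\T_\ve(x),x)$ is singular or regular, and the closure of $I^-(P)$ contains a singular point. If $P$ is singular, then $|t_P-|x||\le C$ and
\[
\sup\{|\p_t^2u(t,x')|:(t,x')\in I^-(P)\}\ge\frac1{C(t_P-t)}\qquad\text{for }t_P/2\le t<t_P .
\]

\textup{(iv)} $T_\ve=\min_{\R^2}\T_\ve$ and $|\ve\sqrt{T_\ve}-\tau_0|\le C\ve$. For $T_\ve/2\le t<T_\ve$,
\[
C^{-1}\le(T_\ve-t)\|\na^2u(t,\cdot)\|_{L^\infty}\le C .
\]
\end{theorem}

\begin{remark}
Ding, Witt and Yin \cite{DWY} obtain $\ve\sqrt{T_\ve}\to\tau_0$ and the blowup rate when $G_0$ has a unique, nondegenerate minimum, their condition (ND). They extend Alinhac's results \cite{A1,A2} for $g_{ij}=g_{ij}(\na u)$, where the lower bound is due to H\"ormander \cite{H}. All these results stop at $t=T_\ve$. Part (iv), which needs no such condition, is the minimum over $x$ of (i). The main content of Theorem~\ref{main} is in the region $t>T_\ve$, up to any fixed multiple of $T_\ve$. Under (ND), \cite{DWY} also shows that the first singular point is unique and that $\na u$ is continuous there. We do not assert this for general data; uniqueness fails in the radial case.
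\end{remark}

\begin{remark}
In three dimensions, shock formation without nondegeneracy goes back to Christodoulou \cite{C}; see also \cite{Sp,HKSW}. The sharp lifespan for irrotational Euler flow is proved in \cite{KWYY}. Parts of the boundary of the maximal development are described in \cite[Chapter~15]{C}. Localized portions are constructed for Euler flows in \cite{SV,AS1,AS2}, under convexity conditions on the data, and whole developments are constructed in spherical symmetry in \cite{ASY}. We know of no published counterpart of (i). For semilinear equations the blowup surface is a classical object \cite{CF}.
\end{remark}

\begin{remark}
Formula \eqref{T0} says that each direction $\th$ blows up at its own time $\ve^{-2}\tau_*(\th)^2$, and that the solution ends on the envelope of the light cones issuing from these points. For example, $\T_0(0)=2\tau_0^2$, so $\T_\ve(x)/T_\ve\to2$ for every fixed $x$ and all data. By (ii), the threshold $\delta_0$ is never approached in the stated range. By (iii), no globally hyperbolic extension, small or not, contains a point $P$ in that range, because the past of $P$ would be compact and would contain $I^-(P)$. Thus the regular part of $\p\Omega$ is a Cauchy horizon.
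\end{remark}

\begin{remark}
The constants depend on $b$. We do not treat the limit $\ve^2|x|\to\infty$ for fixed $\ve$, nor the continuation of $u$ as a weak solution.
\end{remark}

Near the light cone we can say more. Set $\tau=\ve\sqrt r$ and $u=\ve r^{-1/2}G(q,\th,\tau)$. Define functions $v,\phi,w$ of $(z,\th,\tau)$ by
\begin{equation}\label{prof}
\begin{gathered}
v=\p_qF(z,\th),\qquad \phi_z=e^{-F_1\tau}\Bigl(1-F_2\int_0^\tau e^{F_1\tau'}d\tau'\Bigr),\\
\phi=-M+\int_{-M}^z\phi_z\,dz',\qquad w=\int_{-M}^zv\phi_z\,dz' .
\end{gathered}
\end{equation}
As a function of $\tau\ge0$, $\phi_z$ vanishes exactly at $\tau=G_0(z,\th)$.

\begin{theorem}[Geometric Blowup Theorem]\label{geo}
Let $0<\tau_1<b$, $N>0$, and $\W=\Omega\cap\{\tau_1\le\tau\le b,\ |q|\le N\}$. For small $\ve$ there is a smooth function $z$ on $\W$, with $\p_tz>0$, that has the following properties. On $\p\Omega$ we define $z$ by its limit as $t\uparrow\T_\ve(x)$.

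\textup{(i)} In the coordinates $(z,\th,\tau)$, for every $\al$,
\[
|\p^\al(q-\phi)|+|\p^\al(G-w)|+|\p^\al(\p_qG-v)|\le C_\al\ve\quad\text{on }\W .
\]

\textup{(ii)} $\tau\le\tau_*(z,\th)+C\ve$ on $\W$, and $|\tau-\tau_*(z,\th)|\le C\ve$ on $\p\Omega\cap\overline\W$. A point of $\p\Omega\cap\overline\W$ is singular if $\p_zq\to0$ there, and then $|\tau-G_0(z,\th)|\le C\ve$. Otherwise it is regular.

\textup{(iii)} Suppose that $\tau'=G_0(z_0,\th_0)<\infty$, $\p_zG_0(z_0,\th_0)<0$, and $G_0(z,\th_0)>\tau'$ for $z<z_0$. Let $z_*(\th,\tau)$ solve $G_0(z_*,\th)=\tau$ near $z_0$. There is a neighborhood $O$ of $(\th_0,\tau')$ such that, for small $\ve$, all points of $\p\Omega$ over $O$ are singular, and $\T_\ve-r=\phi(z_*,\th,\tau)+O(\ve)$ in $C^k(O)$ for every $k$.
\end{theorem}

The proofs avoid both the eikonal equation and Nash--Moser iteration. We replace $q$ by $s=q-\la(\th)\p_qG$ and $G$ by $H=G-\frac12\la(\p_qG)^2$. This is a variant of the classical Legendre transformation. It turns \eqref{eq} into one equation of Monge--Amp\`ere type with smooth coefficients, and blowup into the vanishing of $\mu=1+\la H_{ss}$. The new equation degenerates at $\mu=0$, but $\mu$ decreases there, which produces a coercive spacetime term. Such a term also occurs in the energy estimates of Alinhac \cite{A1} and Christodoulou \cite{C}, and the idea of unfolding the singularity by a change of variables is Alinhac's. Here the coercive term absorbs all commutators. We estimate on the past of one point at a time, so the shape of $\p\Omega$ need not be known beforehand.

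Section~2 treats the profile, the early times and a continuation criterion. Theorem~\ref{geo} is proved in Section~3 and Theorem~\ref{main} in Section~4.

\smallskip
\textit{Notation\/}: $h=\ve^2$ and $\jb q=(1+q^2)^{1/2}$. The letter $Z$ denotes any of the fields $\p_i$, $t\p_t+x\cdot\p_x$, $x_i\p_t+t\p_i$, $\p_\th$. The function $u_L$ solves $\Box u_L=0$ with data $(\vp_0,\vp_1)$. Lines $x=\mathrm{const}$ are called vertical. The constants $c,C>0$ do not depend on $\ve$.

\section{The profile and the solution before blowup}

We use the following linear facts \cite[\S6.2]{H}. The field $F$ vanishes for $q\le-M$, and
\begin{equation}\label{lin}
|\p_q^j\p_\th^kF|\le C\jb q^{-1/2-j},\qquad|Z^\al u_L|\le C\jb t^{-1/2}\jb q^{-1/2}.
\end{equation}
For bounded $q$ and large $r$, all $Z$-derivatives of $u_L-r^{-1/2}F$ are $O(r^{-3/2})$.

From \eqref{prof} we get $\p_\tau\phi_z=-F_1\phi_z-F_2$, and hence $\p_\tau\phi=aw+\beta v$. Where $\phi_z>0$, the function $V$ defined by $V(\phi,\th,\tau)=w$ therefore satisfies $V_q=v$ and
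\begin{equation}\label{V}
V_{q\tau}+(aV+\beta V_q)V_{qq}=0 .
\end{equation}
For small $\tau$ it is defined for all $q$, and $V|_{\tau=0}=F$.

\begin{lemma}\label{profile}
\textup{(a)} $\tau_0>0$, and $\tau_*(\th)<\infty$ for all but finitely many $\th$.

\textup{(b)} For each $b$ there is $c_*>0$ such that, for $0\le\tau\le b$ and $0\le\eta\le c_*$,
\begin{gather*}
\phi_z\le c_*\ \Rightarrow\ F_2\ge c_*,\qquad|\phi_z|\le c_*\ \Rightarrow\ \p_\tau\phi_z\le-c_*,\\
\phi_z\ge-\eta\ \Rightarrow\ G_0\ge\tau-C\eta,\qquad\phi_z\le\eta\ \Rightarrow\ G_0\le\tau+C\eta .
\end{gather*}
The functions $\min(\tau_*(z,\th),b)$ and $\min(\tau_*(\th),b)$ are Lipschitz.

\textup{(c)} For $\tau\le b$, the functions $w$ and $\phi-z$ are bounded, and $\frac12\le\phi_z\le2$ for large $z$. The branch of $V$ defined by large $z$ satisfies $|\p_q^j\p_{\th,\tau}^\al V|\le Cq^{-j}$ for large $q$.
\end{lemma}

\begin{proof}
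(a) Since $F_1$ and $F_2$ are bounded, $\tau_0>0$. The function $\beta$ has finitely many zeros. If $F(\cdot,\th)\equiv0$, then $\hat\vp_1(\rho\omega)=i\rho\hat\vp_0(\rho\omega)$ for all $\rho\in\R$. If this holds for infinitely many $\th$, it holds for all $\th$ by analyticity. Replacing $(\rho,\omega)$ by $(-\rho,-\omega)$ then shows that the data vanish.

For each remaining $\th$, the function $f=-\beta\p_qF$ is nonzero, has integral zero, and tends to zero at both ends. We have $F_2=f'$ and $F_1=(a/\beta)f$. There is a point with $f'>0$, $f>0$, and another with $f'>0$, $f<0$. At one of them $F_1\ge0$, and there $G_0<\infty$.

(b) By \eqref{prof}, $\phi_z\le c_*$ forces $F_2\int_0^\tau e^{F_1\tau'}d\tau'\ge1/2$ if $c_*$ is small. So $F_2\ge c$, and $e^{F_1\tau}\phi_z$ decreases at a rate at least $c$ on $[0,b+1]$. This gives the four implications. Since $\phi_z$ has bounded gradient, the last one shows that $\min(G_0,b)$ is Lipschitz. Taking infima preserves this property.

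(c) By \eqref{lin}, $v$ and $\phi_z-1$ are symbols of order $-3/2$ in $z$. Hence $w$ and $\phi-z$ are symbols of order $0$.
\end{proof}

The next lemma is the standard vector field estimate, with a source term. Let $E_k(t)=\sum_{|\al|\le k}\|\na Z^\al u(t)\|_{L^2}$.

\begin{lemma}\label{small}
There are $c_0,C>0$, depending only on $g$ and $M$, with the following property. Let $u$ be a local smooth solution of $\mathcal N(u)=f$ starting at $t_0\ge0$, where $f$ is smooth on $[t_0,T]\times\R^2$, and $f$ and the data vanish for $q\le-M$. If
\[
E_8(t_0)+\sum_{|\al|\le8}\int_{t_0}^T\|Z^\al f\|_{L^2}\,dt\le\delta\le c_0\jb T^{-1/2},
\]
then $u$ exists and is smooth up to time $T$, and $E_8\le C\delta$.
\end{lemma}

\begin{proof}
The Klainerman--Sobolev inequality \cite{H} and integration in $r$ give
\begin{equation}\label{KS}
|\na Z^\al u|+\jb q^{-1}|Z^\al u|\le CE_{|\al|+2}\jb t^{-1/2}\jb q^{-1/2}.
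\end{equation}
We also use $\jb q|\na\psi|\le C\sum|Z\psi|$, and the Hardy inequality $\|\jb q^{-1}\psi\|_{L^2}\le C\|\na\psi\|_{L^2}$ for $\psi$ supported in $q\ge-M$ \cite{L}.

For $|\al|\le k$, the expression $\sum g_{ij}\p_{ij}Z^\al u$ is a combination of derivatives of $f$ and of terms $Z^{\gamma}(g-g(0))\,\na^2Z^{\gamma'}u$ with $|\gamma|+|\gamma'|\le k$ and $|\gamma'|<k$. In each such term, move a factor $\jb q^{-1}$ from the second factor to the first, and estimate the factor of lower order by \eqref{KS}. The $L^2$ norm is then at most $C_k\jb t^{-1/2}E_{[k/2]+3}E_k$, as long as $E_{[k/2]+3}$ is bounded. The energy inequality yields
\begin{equation}\label{Ek}
E_k(t)\le CE_k(t_0)+C_k\int_{t_0}^t\Bigl(\sum_{|\al|\le k}\|Z^\al f\|_{L^2}+\jb{t'}^{-1/2}E_{[k/2]+3}E_k\Bigr)dt' .
\end{equation}
For $k=8$ this closes by continuity if $c_0$ is small. For $k>8$ it is linear in $E_k$.
\end{proof}

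\begin{lemma}\label{early}
Let $\tau_1>0$ be sufficiently small and $t_1=\tau_1^2/h$. For small $\ve$, the set $\Omega$ contains $\{t\le4t_1\}$ and $\{q<-M\}$, and $u=0$ on the latter. For $t\le4t_1$,
\begin{equation}\label{diff}
E_k\le C_k\ve,\qquad\|\na Z^\al(u-\ve u_L)\|_{L^2}\le C_\al\ve^2\jb t^{1/2},
\end{equation}
with constants independent of $\tau_1$. For each $N$, $G-V=O(\ve)$ in every $C^k$ norm on $\{\tau_1/4\le\tau\le\tau_1,\ |q|\le N\}$.
\end{lemma}

\begin{proof}
Lemma~\ref{small} and induction in \eqref{Ek} give existence and $E_k\le C_k\ve$ for $t\le4t_1$. This solution, extended by zero to $\{q<-M\}$, is a development. The same product estimate gives $\|Z^\al\Box u\|_{L^2}\le C\ve^2\jb t^{-1/2}$, and \eqref{diff} follows.

Use the variables $(q,\th,r)$ on $|q|\le N'$, $r\ge r_0$, $\tau\le\tau_1$, where $N'$ and then $r_0$ are large constants. In this proof, $O(\cdot)$ includes all derivatives by $\p_q$, $\p_\th$ and $r\p_r=(t\p_t+x\cdot\p_x)-q\p_t$. Let $G_L=r^{1/2}u_L$. By \eqref{KS} and \eqref{diff},
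\[
G=O(1),\qquad G-G_L=O(\ve r^{1/2}),\qquad G_L-F=O(r^{-1}).
\]
Equation \eqref{eq} reads
\[
2G_{qr}-G_{rr}-r^{-2}(G_{\th\th}+\tfrac14G)+\ve r^{-1/2}(aG+\beta G_q)G_{qq}=O(\ve r^{-3/2}+\ve^2r^{-1}).
\]
Subtract the linear equation for $G_L$, and put $\hat G=G-G_L+F$ and $Y=\hat G-V$. Since $2\p_r=\ve r^{-1/2}\p_\tau$, comparison with \eqref{V} gives
\[
\bigl(\p_\tau+(a\hat G+\beta\hat G_q)\p_q\bigr)Y_q+(aY+\beta Y_q)V_{qq}=O(h\tau^{-2}),\qquad Y=\int_{-M}^qY_q .
\]
At $\tau=\ve\sqrt{r_0}$ all $(q,\th)$-derivatives of $Y$ are bounded by $C\ve$, and the integral of $h\tau^{-2}$ from there is at most $C\ve$. By \eqref{KS}, the speed is at most $C\sqrt{N'}$ with $C$ independent of $N'$.

Apply Gronwall's inequality along characteristics on $q\le N'-C\sqrt{N'}\tau$, a region that contains $q\le N$ if $N'$ is large. All $(q,\th)$-derivatives of $Y$ are bounded by $C\ve$ there. For $\tau\ge\tau_1/4$ the equation gives the $\tau$-derivatives, and $G-\hat G=O(h)$.
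\end{proof}

\begin{lemma}\label{cont}
Let $P\in\p\Omega$. It is impossible that every point of $\overline{I^-(P)}\cap\p\Omega$ is regular and has $|u|+|\na u|\le\delta_0/2$.
\end{lemma}

\begin{proof}
Assume the contrary, and let $P'=(t',x')$ be an earliest point of this nonempty compact set. Let $\bar u$ be a smooth extension of $u$ near $P'$. For small $\eta>0$, local existence gives a solution $u'$, with $|u'|+|\na u'|<\delta_0$, on the cone
\[
\mathcal C=\{t\ge t'-\eta,\ |x-x'|\le3(t'+\eta-t)\},
\]
with the Cauchy data of $\bar u$ on the base. By uniqueness on each $J^-$, $u'=u$ on $\Omega\cap\mathcal C$.

For small $\rho>0$ the point $(t'-\rho,x')$ belongs to $I^-(P)$, and its pasts in $\mathcal C$ for $u$ and $u'$ coincide. Letting $\rho\to0$, we see that the causal past of $P'$ for $u'$ lies in $\overline{I^-(P)}$. Its section at time $t'-\eta$ is compact, and lies in $\Omega$ by the choice of $P'$. The same is then true of the corresponding section for $(t'+\rho,x')$ if $\rho$ is small. Adding the timelike past of that point in $\mathcal C$ to $\Omega$ gives a development that contains $P'$. This contradicts maximality.
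\end{proof}

\section{Proof of the Geometric Blowup Theorem}

We may assume that $\tau_1$ is as in Lemma~\ref{early}. Let $B>b$, apply Lemma~\ref{profile} for $\tau\le B+2$, and put $K=2+\sup|aw+\beta v|$ over this range. For $N^*>N+Kb$ we work in
\[
\W^*=\Omega\cap\{\tau\ge\tau_1/4,\ t\le B^2/h,\ -M-1\le q\le N^*-K\tau\}.
\]
The region $q<-M$ is trivial, and we set $z=q$ there.

\subsection{The contact transformation}

In the variables $(q,\th,\tau)$ we have $u=h\tau^{-1}G$ and $\p_i=\nu_i\p_q+h\Theta_i$, where $\Theta_0=0$ and $(\Theta_1,\Theta_2)=(2\tau)^{-1}\omega\,\p_\tau+\tau^{-2}\omega^\perp\p_\th$. With $j,k$ summed over $\{\th,\tau\}$, it follows that
\begin{equation}\label{P}
h^{-1}r\,\mathcal N(u)=\mathcal P(G)\equiv\mathsf AG_{qq}+\mathsf B^jG_{qj}-h\mathsf C^{jk}G_{jk}+h\mathsf D .
\end{equation}
The coefficients are smooth functions of $h,\th,\tau,G$ and the first derivatives of $G$, down to $h=0$. At $h=0$,
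\[
\mathsf A=aG+\beta G_q,\qquad\mathsf B^j\p_j=\p_\tau,\qquad\mathsf C=\operatorname{diag}\bigl(\tau^{-3},(4\tau)^{-1}\bigr).
\]

Let $\la=\kappa\beta(\th)$, where $\kappa\in(0,1]$ is fixed so that $\kappa|F_2|\le c_*/2$. Where $1-\la G_{qq}>0$, introduce
\[
s=q-\la G_q,\qquad y=(s,\th,\tau),\qquad H(y)=G-\tfrac12\la G_q^2 .
\]
Then $H_s=G_q$ and $q=s+\la H_s$. Put
\begin{equation}\label{mu}
\mu=\p_sq=1+\la H_{ss}=(1-\la G_{qq})^{-1},\qquad q_j=\p_j(\la H_s).
\end{equation}
Derivatives of $G$ are taken at fixed $q$, and those of $H$ at fixed $s$. The chain rule gives
\begin{equation}\label{jets}
\begin{gathered}
G_j=H_j-\tfrac12\la_jH_s^2,\qquad G_{qq}=H_{ss}/\mu,\qquad G_{qj}=H_{sj}-q_jG_{qq},\\
G_{jk}=H_{jk}-\tfrac12\la_{jk}H_s^2-\la_jH_sH_{sk}-q_kG_{qj}.
\end{gathered}
\end{equation}
Each second derivative of $G$ has only one factor $\mu$ in its denominator. Hence $\mathcal M(H)=\mu\mathcal P(G)$ is a smooth function of $h$, $y$ and the $2$-jet of $H$, also where $\mu\le0$. We have $\mathcal M=\mathcal M_0+h\mathcal M_1$, with $\mathcal M_1$ smooth and
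\[
\mathcal M_0(H)=H_{s\tau}+A_0H_{ss},\qquad A_0=a(H+\tfrac12\la H_s^2)+\beta H_s .
\]

Let $\mathcal L=p^{lm}\p_{lm}$ be the second-order part of the linearization of $\mathcal M$ at our solution $H$. The derivatives $H_{jk}$ enter $\mathcal M$ only through $-h\mu\mathsf C^{jk}H_{jk}$. So, with $\xi'=(\xi_\th,\xi_\tau)$, the symbol of $\mathcal L$ is
\begin{equation}\label{symbol}
p(\xi)=\xi_s\,(L\cdot\xi)-h\mu\,\mathsf C(\xi',\xi'),\qquad L=\p_\tau+A_0\p_s+hL_1,
\end{equation}
where the coefficients of the vector field $L_1$ are smooth functions of $h$, $y$ and the $2$-jet of $H$.

To identify $p$, vary the Hessian of $H$ in the direction $\xi\otimes\xi$. Use \eqref{mu}, \eqref{jets} and the identity $\la_jH_s+\la G_{qj}=q_j/\mu$. To first order, the Hessian of $G$ varies by $\tilde\xi\otimes\tilde\xi$, where $\tilde\xi_q=\xi_s/\mu$ and $\tilde\xi_j=\xi_j-q_j\tilde\xi_q$. This $\tilde\xi$ is the covector $\xi$ written in the old coordinates. Since $\mathcal P(G)=0$, $p$ is $\mu$ times the principal symbol of \eqref{P}, and defines the same causal structure as $g$.

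The vector $\p_s=\mu\p_t$ is future timelike. So the future causal covectors are those with
\begin{equation}\label{cone}
\xi_s>0,\qquad\xi_s\,(L\cdot\xi)\ge h\mu\,\mathsf C(\xi',\xi').
\end{equation}
In particular $L$ is a future causal vector.

\subsection{The profile in the new variables}

By Lemma~\ref{profile}(b) and the choice of $\kappa$,
\[
\p_z(\phi-\la v)=\phi_z+\kappa F_2\ge\kappa c_*/2\qquad\text{wherever }\phi_z\ge-\kappa c_*/2 .
\]
Let $\mathcal G$ be the open set of $(z,\th,\tau)$, $0<\tau<B+2$, such that $\phi_z(z',\th,\tau)>-\kappa c_*/2$ for all $z'\le z$. Then $\Phi_0=(\phi-\la v,\th,\tau)$ is a diffeomorphism of $\mathcal G$ onto its image. Define $H_0$ there by $H_0\circ\Phi_0=w-\frac12\la v^2$. All derivatives of $\Phi_0^{-1}$ and $H_0$ are bounded, and $\p_sH_0=v$.

Because $\p_\tau\phi=aw+\beta v$, the field $L_0=\p_\tau+A_0(H_0)\p_s$ is the derivative in $\tau$ at fixed $z$. Thus $\mathcal M_0(H_0)=L_0v=0$. Moreover,
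\begin{equation}\label{mu0}
\mu_0\equiv1+\la\p_s^2H_0=\frac{\phi_z}{\phi_z+\kappa F_2},\qquad L_0\mu_0=\frac{\kappa F_2\,\p_\tau\phi_z}{(\phi_z+\kappa F_2)^2}.
\end{equation}
Hence $L_0\mu_0\le-c$ where $|\mu_0|\le c$.

Call $P\in\W^*$ \emph{good} if, on the whole vertical segment from $q=-M-1$ to $P$,
\begin{equation}\label{good}
1-\la G_{qq}>0,\qquad y\in\Phi_0(\mathcal G),\qquad\sum_{|\al|\le11}|\p_y^\al(H-H_0)|<\ve^{1/2}.
\end{equation}
Call $P$ \emph{nearly good} if this holds with $\le$ in the last inequality. The good points form a relatively open set. On nearly good points the map to $y$ is an injective local diffeomorphism, and we define $z$ by $y=\Phi_0(z,\th,\tau)$.

For $\tau\le\tau_1$, Lemma~\ref{early} and the inverse function theorem give $H-H_0=O(\ve)$ in every $C^k$. So all points with $\tau\le\tau_1$ are good, as are those with $q\le-M$.

At nearly good points, $0<\mu=\mu_0+O(\ve^{1/2})\le C$, and $L\mu\le-c$ where $\mu\le c$. Since $\mu_s$ is bounded, we can fix $\varsigma>0$ so small that the future timelike field $X=L+\varsigma\p_s$ satisfies
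\begin{equation}\label{Xmu}
X\mu\le-c+C\mu .
\end{equation}

At these points $|\mathsf A|\le K-3/2$. By \eqref{P}, the covectors $d(q+K\tau)\pm c\ve^{-1}d\th$ are therefore future timelike if $c$ is small. The vector $\p_\tau+K\p_q$ is also future timelike: a causal covector with $\xi_q=1$ satisfies $\mathsf A+\xi_\tau+Ch|\xi'|\ge ch|\xi'|^2$, and so $\xi_\tau\ge-\mathsf A-Ch$.

In the next two lemmas we assume:
\begin{equation}\label{A}
\tau(P)\ge\tau_1,\quad q(P)\ge-M,\quad P\in\W^*,\quad\text{and }\W^*\cap J^-(P)\text{ is nearly good}.\tag{A}
\end{equation}
Put
\[
D_P=J^-(P)\cap\{t\ge t_1/9,\ q\ge-M-1\}.
\]
Along a past-directed causal curve from $P$, the function $q+K\tau$ decreases while the curve is in $\W^*$. A curve that enters $q<-M$ has $q$ nonincreasing from then on. As $\tau^2=h(t-q)$, it follows that $D_P\subset\W^*$. The two timelike covectors above give $|\th-\th(P)|\le C\ve$ on $D_P$. We identify $D_P$ with its image in $y$-space, whose volume is thus
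\begin{equation}\label{vol}
|D_P|\le C\ve .
\end{equation}

\subsection{The energy estimate}

Let $\psi=s+K\tau$ and $\|f\|^2=\int_{D_P}e^{-\Lambda\psi}f^2\,dy$.

\begin{lemma}\label{energy}
Assume \eqref{A}. Let $f$ be smooth and vanish for $\tau\le\tau_1/2$ and for $q\le-M$. For small $\ve$ and all $\Lambda\ge\Lambda_0$,
\[
\|f\|+\|f_s\|+\ve\|\na_yf\|\le C\Lambda^{-1/2}\|\mathcal Lf\|,
\]
where $C$ and $\Lambda_0$ are independent of $P$ and $\ve$.
\end{lemma}

\begin{proof}
Put $f'=(f_\th,f_\tau)$, $n^2=h\mu\,\mathsf C(f',f')$, $e=f_s^2+(Lf)^2+n^2$, and
\[
\mathcal J^l=2p^{lm}f_m\,Xf-X^l\,p(df).
\]
For a covector $\eta$, expanding \eqref{symbol} gives
\begin{equation}\label{flux}
\eta_l\mathcal J^l=\eta_s(Lf)^2+\varsigma(L\cdot\eta)f_s^2+(L\cdot\eta+\varsigma\eta_s)n^2-2h\mu\,\mathsf C(\eta',f')(Lf+\varsigma f_s).
\end{equation}
If $\eta$ satisfies \eqref{cone}, then $|h\mu\mathsf C(\eta',f')|\le n\sqrt{\eta_s\,L\cdot\eta}$, and completing two squares shows that \eqref{flux} is nonnegative. For $\eta=d\psi$ we have $\eta_s=1$ and $L\cdot\eta\ge1$, and the last term is $O(\ve e)$. So $\psi_l\mathcal J^l\ge ce$.

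Next,
\[
\begin{aligned}
\p_l\mathcal J^l={}&2\mathcal Lf\,Xf+2(\p_lp^{lm})f_mXf+2p^{lm}f_m(\p_lX^i)f_i\\
&-(\p_lX^l)p(df)-(Xp^{lm})f_lf_m .
\end{aligned}
\]
The coefficients $p^{l\th}$ and $X^\th$, and their first derivatives, are $O(h)$. Also $|f_\tau|\le C(e^{1/2}+h|f_\th|)$. Hence
\[
\p_l\mathcal J^l=2\mathcal Lf\,Xf+h(X\mu)\,\mathsf C(f',f')+O(e+h^2f_\th^2).
\]
By \eqref{Xmu}, the second term is at most $-ch|f'|^2+Ce$.

Integrate $\p_l(e^{-\Lambda\psi}\mathcal J^l)$ over $D_P$. The function $f$ vanishes near the faces $t=t_1/9$ and $q=-M-1$. The rest of the boundary lies in $\p J^-(P)$. This is an achronal Lipschitz graph, whose outer conormal is future causal almost everywhere. So the boundary flux is nonnegative. For large $\Lambda$ and small $h$ we obtain
\[
\int_{D_P}e^{-\Lambda\psi}\bigl(\Lambda e+h|f'|^2\bigr)\le C\|\mathcal Lf\|\,\|Xf\| .
\]
As $(Xf)^2\le Ce$, the left side is at most $C\Lambda^{-1}\|\mathcal Lf\|^2$. Finally, integrating $\p_s(e^{-\Lambda\psi}f^2)$ gives $\Lambda\|f\|\le2\|f_s\|$.
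\end{proof}

\subsection{Pointwise estimates}

The light cones collapse as $\mu\to0$. The next lemma shows that $D_P$ still contains a cusp of fixed size.

\begin{lemma}\label{cusp}
There are $c_1,\rho_0>0$ such that, under \eqref{A}, the following holds. Let $\Gamma(\rho)$ be the integral curve of $-X$ from $P$, and $\mathcal B=[-1,1]\times[-\ve,\ve]\times[-1,1]$. Then $\Gamma(\rho)+c_1\rho^2\mathcal B\subset D_P$ for $0\le\rho\le\rho_0$.
\end{lemma}

\begin{proof}
It suffices to show that the curves $\Gamma(\rho)+c_1\rho^2\zeta$, $\zeta\in\mathcal B$, are past timelike as long as all of them lie in $D_P$. They then remain in $J^-(P)$ by continuity, and for small $\rho_0$ they do not reach the other two faces. At $\rho=0$ they are tangent to the timelike vector $-X$.

By \eqref{Xmu}, $\mu\ge c\rho$ on $\Gamma$. The same holds on the boxes if $c_1$ is small. Since $\na X^\th=O(h)$, the tangent vector of each curve differs from $-X$ at the same point by an element of $Cc_1\rho\mathcal B$. For $\xi$ as in \eqref{cone},
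\[
|\xi_s|+\ve|\xi_\th|+|\xi_\tau|\le C\mu^{-1/2}X\cdot\xi .
\]
So this difference, paired with $\xi$, is at most $Cc_1\rho^{1/2}X\cdot\xi\le\frac12X\cdot\xi$.
\end{proof}

\begin{proposition}\label{apriori}
For small $\ve$, every point of $\W^*$ is good, and $|\p_y^\al(H-H_0)|\le C_\al\ve$ on $\W^*$ for all $\al$.
\end{proposition}

\begin{proof}
Let $\chi_0(\tau)$ be smooth, equal to $1$ for $\tau\le\tau_1/2$ and to $0$ for $\tau\ge\tau_1$. Put $H_a=H_0+\chi_0(H-H_0)$ and $W=H-H_a$. All derivatives of $H_a$ are bounded, and $\mathcal M(H_a)=O(\ve)$ in every $C^k$.

\smallskip
\textit{Step 1\/}: Assume \eqref{A}, and suppose that the derivatives of $W$ up to order $m\ge11$ are bounded on $D_P$. We show that
\begin{equation}\label{gain}
|\p^\al W(P)|\le C\ve\qquad\text{for }|\al|\le2m-10 .
\end{equation}

Let $k=2m-4$, and apply $\p^\al$, $|\al|\le k$, to $\mathcal M(H)-\mathcal M(H_a)=-\mathcal M(H_a)$. In each resulting product, at most one factor is a derivative of order greater than $k/2+2=m$. The derivatives of $W$ of order $k+2$ occur only in $\mathcal L\p^\al W$. Those of order $k+1$ that come from $\mathcal M_0$ contain $\p_s$, and those from $h\mathcal M_1$ carry the factor $h$. Therefore
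\[
|\mathcal L\p^\al W|\le C_k\ve+C_k\sum_{|\gamma|\le k}\bigl(|\p^\gamma W|+|\p_s\p^\gamma W|+h|\na\p^\gamma W|\bigr).
\]
Apply Lemma~\ref{energy} to each $\p^\al W$, sum, and take $\Lambda$ large in terms of $C_k$. The sum on the right is absorbed. With \eqref{vol} we get
\[
\|W\|_{H^k(D_P)}\le C\ve|D_P|^{1/2}\le C\ve^{3/2}.
\]
The box in Lemma~\ref{cusp} has volume $c\ve\rho^6$ and sides at most $1$. Sobolev's inequality on it gives
\[
|\p^\al W(\Gamma(\rho))|\le C\ve\rho^{-3}\qquad\text{for }|\al|\le k-2 .
\]
Integrating four times along $\Gamma$ from $\rho_0$ toward $0$ improves $\rho^{-3}$ successively to $\rho^{-2}$, $\rho^{-1}$, $1+|\ln\rho|$ and $1$, at the cost of four derivatives. This proves \eqref{gain}.

\smallskip
\textit{Step 2\/}: Suppose that some $P_0\in\W^*$ is not good. Such points form a closed subset of $\Omega$, so there is an earliest one $P$ in the compact set $J^-(P_0)$.

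On the vertical segment below $P$ we have $1-\la G_{qq}=1/\mu\ge c$. The function $z$ is increasing and bounded there. Also $\phi_z\ge-C\ve^{1/2}$, by \eqref{mu0} and $\mu>0$. Passing to the limit shows that $P$ is nearly good, so \eqref{A} holds. Step~1 with $m=11$ then shows that $P$ is good if $\ve$ is small. This is a contradiction.

Thus all points are good. Since $2m-10>m$, induction on $m$ gives the bounds of all orders, with no further restriction on $\ve$.
\end{proof}

Since $q=s+\la H_s$, $G=H+\frac12\la H_s^2$ and $G_q=H_s$, this proves Theorem~\ref{geo}(i). It also gives $\mu=\mu_0+O(\ve)$ and $Lz=O(\ve)$. By \eqref{cone}, $d(z+C\ve\tau)$ is then future causal for large $C$. Together with $\tau^2=h(t-q)$, this shows that for $P'\in D_P$
\begin{equation}\label{mono}
|\th(P')-\th(P)|\le C\ve,\qquad z(P')\le z(P)+C\ve,\qquad\tau(P')\le\tau(P)+C\ve .
\end{equation}

\subsection{The boundary}

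Let $\mathcal S$ be the set of points of $\p\Omega$ with $t<B^2/h$ and $q+K\tau<N^*$. It contains $\p\Omega\cap\overline\W$, and $\Omega$ coincides with $\W^*$ near $\mathcal S$. If $P\in\mathcal S$, then $\overline{I^-(P)}\cap\p\Omega\subset\mathcal S$.

\smallskip
\textit{Proof of\/} (ii). The derivatives of $\mu^2$ in the coordinates $(q,\th,\tau)$ are $2\mu_s$ and $2\mu\mu_j-2q_j\mu_s$, which are bounded. As $\T_\ve$ is Lipschitz, $\mu$ extends continuously to $\mathcal S$. Note that $\p_zq=\mu(\phi_z+\kappa F_2)$ is comparable to $\mu$.

If $\mu(P)>0$, all derivatives of $u$ are bounded near $P$ in the Lipschitz domain $\Omega$, so $P$ is regular. If $\mu(P)=0$, then $P$ is singular, because $\p_t^2u=h\tau^{-1}G_{qq}$ and $\la G_{qq}=1-1/\mu$. In that case $|\phi_z|\le C\ve$, and Lemma~\ref{profile}(b) gives $|\tau-G_0|\le C\ve$.

On every vertical segment in $\W^*$ we have $\mu>0$, so $\phi_z\ge-C\ve$. By Lemma~\ref{profile}(b), $\tau\le\tau_*(z,\th)+C\ve$.

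Now let $P\in\mathcal S$. By Lemma~\ref{cont} there are points $P_n\in I^-(P)$ that converge to a singular point, so that $\mu(P_n)\to0$. For large $n$ we have $\tau_*(z,\th)\le G_0\le\tau+C\ve$ at $P_n$. By \eqref{mono}, and since $\tau_*$ is nonincreasing in $z$ and Lipschitz after truncation,
\begin{equation}\label{chain}
\tau_*(z(P),\th(P))\le\tau(P_n)+C\ve\le\tau(P)+C\ve .
\end{equation}
This proves (ii).

\smallskip
\textit{Proof of\/} (iii). Take $b$ and $N$ large. For $(\th,\tau)$ near $(\th_0,\tau')$, the first zero of $\phi_z(\cdot,\th,\tau)$ is $z_*$, it is simple, and $|\phi_z|\ge c\min(1,|z-z_*|)$ for $z\le z_*+c$. So $z\le z_*+C\ve$ on the vertical line over $(\th,\tau)$. The line therefore meets $\p\Omega$ at a point $P\in\mathcal S$.

Let $P_n$ be as above. By \eqref{chain} and (ii), $\tau(P_n)=\tau(P)+O(\ve)$. Since $\phi_z=O(\ve)$ at $P_n$, \eqref{mono} gives $z(P_n)=z_*+O(\ve)$. By \eqref{mono} again, causal curves from $P_n$ to points just below $P$ stay within $O(\ve)$ of $(z_*,\th,\tau)$. There $\mu_s\le-c$ and $L\mu\le-c$, so $-d\mu$ is future timelike by \eqref{cone}. Hence $\mu(P)\le\mu(P_n)\to0$, and $P$ is singular.

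For small $\eta>0$, the level set $\mu=\eta$ near $z_*$ is thus a graph $z=z_\eta(\th,\tau)$ over a fixed neighborhood $O$. By Proposition~\ref{apriori} and the implicit function theorem, it is $O(\ve)$-close in every $C^k$ to the level set $\mu_0=\eta$, uniformly in $\eta$. Evaluate $q=\phi+O(\ve)$ on this graph and let $\eta\to0$. This proves (iii). \qed

\section{Proof of the Main Theorem}

We first show that no singularity forms far behind the front.

\begin{proposition}\label{interior}
Let $B>1$ and $T=B^2/h$. There are $\tau_1,Q>0$ such that, for small $\ve$, the solution $u$ agrees on $\Omega\cap\{t_1\le t\le T,\ q\ge3Q\}$ with a function $\tilde u\in C^\infty([t_1,T]\times\R^2)$ that satisfies $|\tilde u|\le C\ve$ and $|\na\tilde u|+|\na^2\tilde u|\le Ch$.
\end{proposition}

\begin{proof}
We shall choose $\tau_1$ small, then $Q$ large, and then $\ve$ small. A subscript $Q$ indicates dependence on $Q$.

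\smallskip
\textit{Step 1\/}: Extension in a strip. Let
\[
\Sigma=\{Q\le q\le8Q,\ \tau_1/2\le\tau\le B\},\qquad\Sigma'=\{Q/2\le q\le9Q,\ \tau_1/4\le\tau\le B+1\},
\]
and $\bar\tau(\th)=\min(\tau_*(\th),B+1)$. For large $Q$, Theorem~\ref{geo} and Lemma~\ref{profile}(c) show that $z$ is large and $\p_zq\ge1/4$ on $\Omega\cap\Sigma'$. Hence $G-V=O_Q(\ve)$ in every $C^k$ there, where $V$ is the branch of Lemma~\ref{profile}(c). By Theorem~\ref{geo}(ii), applied on vertical lines, we have within $\Sigma'$
\begin{equation}\label{incl}
\{\tau\le\bar\tau(\th)-C_Q\ve\}\subset\Omega\subset\{\tau\le\bar\tau(\th)+C_Q\ve\}.
\end{equation}

We claim that two points of $\Omega\cap\Sigma$ at small distance $d$ in $(q,\th,\tau)$ are joined in $\Omega\cap\Sigma'$ by a path of length at most $C_Qd^{1/3}$.

If $d\le\ve^3$, move both points down vertically by $Cd/h$ and join them by a segment. This path lies in $\Omega$ because $\T_\ve$ is $2$-Lipschitz, and $d/h\le d^{1/3}$. If $d\ge\ve^3$, move both points along the past timelike field $-(\p_\tau+K\p_q)$ by $C_Q(d+\ve)$ and join them by a segment. This path lies in $\Omega$ by \eqref{incl}, since $\bar\tau$ is Lipschitz, and $\ve\le d^{1/3}$. The claim follows.

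Taylor's formula of order $3m+2$ along these paths shows that the jet of $G-V$ on $\overline{\Omega\cap\Sigma}$ satisfies Whitney's conditions of every order $m$, with constants $O_Q(\ve)$. By Whitney's extension theorem \cite[Chapter~I]{Ma}, this jet has a $C^\infty$ extension $f_\infty$, and a $C^{10}$ extension $f_{10}$ of norm $O_Q(\ve)$. The difference $f_\infty-f_{10}$ is flat to order $10$ on the set, so it can be approximated in $C^{10}$ by smooth functions that vanish near the set. Subtracting one of them from $f_\infty$, we obtain $\tilde G\in C^\infty(\Sigma)$ with
\[
\tilde G=G\ \text{ on }\Omega\cap\Sigma,\qquad\|\tilde G-V\|_{C^{10}(\Sigma)}=O_Q(\ve).
\]

\smallskip
\textit{Step 2\/}: A problem with a source. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_Q=\chi(q/Q)$. For $t_1\le t\le T$ set
\[
U=\ve r^{-1/2}\chi_Q\tilde G\quad(q\le8Q),\qquad f=\bigl(1-\chi(q/Q-5)\bigr)\mathcal N(U).
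\]
Then $f$ is supported in $Q\le q\le7Q$, equals $\mathcal N(U)$ for $q\le6Q$, and vanishes on $\Omega\cap\{q\ge2Q\}$.

On $\Sigma$ the fields $Z$ are combinations of $Q\p_q,\p_\th,\p_\tau$, with coefficients that are bounded together with their derivatives by these three fields. By \eqref{P} and Lemma~\ref{profile}(c),
\[
|Z^\al f|\le\ve^2t^{-1}\bigl(CQ^{-1}+O_Q(\ve)\bigr),\qquad|\al|\le8 .
\]
The support at time $t$ has area at most $CQt$. So, for small $\ve$,
\[
\sum_{|\al|\le8}\int_{t_1}^T\|Z^\al f\|_{L^2}\,dt\le C(B,\tau_1)\,\ve Q^{-1/2}.
\]

Let $\tilde u$ solve $\mathcal N(\tilde u)=f$ with the Cauchy data of $\chi_Qu$ at $t_1$. For $t$ near $t_1$ we have $\tilde u=\chi_Qu$, since this function solves the same equation. Write $u=\ve u_L+(u-\ve u_L)$. Use \eqref{lin} and $\jb q|\na\psi|\le C\sum|Z\psi|$ for the first part, and \eqref{diff} and the Hardy inequality for the second. This gives
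\[
\sum_{|\al|\le8}\|\na Z^\al\tilde u(t_1)\|_{L^2}\le C_1\ve(Q^{-1}+\tau_1),
\]
with $C_1$ independent of $\tau_1$ and $Q$.

Choose $\tau_1$ and then $Q$ so that the sum $\delta$ of the last two bounds is at most $c_0\ve/(2B)$. By Lemma~\ref{small}, $\tilde u$ is smooth up to time $T$. The stated bounds follow from \eqref{KS}.

\smallskip
\textit{Step 3\/}: Identification. By \eqref{KS}, future causal curves for $g(\tilde u,\na\tilde u)$ satisfy $dq/dt\ge-C\delta\jb t^{-1/2}\jb q^{1/2}$. Going backward, $\jb q^{1/2}$ can therefore increase by at most $Cc_0$ while $q\ge0$. For large $Q$, the past of $\{q\le5Q\}$ lies in $\{q<6Q\}$. By uniqueness, $\tilde u=U$ for $q\le5Q$.

In particular $\tilde u=u$ on $\Omega\cap\{2Q\le q\le5Q\}$. So $(\tilde u-u)\mathbf 1_{\{q\ge3Q\}}$ is smooth on $\Omega\cap\{t_1\le t\le T\}$. It has zero data at $t_1$, and solves a homogeneous linear wave equation with principal part $g(u,\na u)$. Hence it vanishes on every $J^-(P)$.
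\end{proof}

We now prove Theorem~\ref{main}. We may assume $b>\tau_0^2+1$. Put $B=(b+2\tau_0^2)^{1/2}+2$, take $\tau_1$ and $Q$ from Proposition~\ref{interior}, and apply Section~3 to a region that contains $\{\tau_1/4\le\tau\le B+1,\ |q|\le9Q\}$.

Lemma~\ref{early}, Theorem~\ref{geo} and Proposition~\ref{interior} together cover $\Omega\cap\{t\le T\}$. On this set $|u|+|\na u|\le C\ve$, so the speed of light is $1+O(\ve)$. Every point of $\p\Omega$ with $t<T$ is regular or singular, and the singular ones have $-M\le q\le3Q$. By Lemma~\ref{cont}, each of these boundary points has a singular point in the closure of its past.

\smallskip
(i) \textit{The local lifespan.} Let $\bar x=hx$ and $|\bar x|\le b$. Then $\T_0(\bar x)\le b+2\tau_0^2$. Let $\th$ attain the infimum in \eqref{T0}, so that $\tau_*(\th)\le B-2$. By \eqref{incl}, the point $(|x_\th|+Q,x_\th)$ with $x_\th=h^{-1}(\tau_*(\th)+C\ve)^2\omega$ is not in $\Omega$ if $C$ is large. Segments of speed at most $1-C\ve$ are timelike in $\Omega\cap\{t\le T\}$. Therefore
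\[
\T_\ve(x)\le|x_\th|+Q+(1+C\ve)|x-x_\th|\le h^{-1}\bigl(\T_0(\bar x)+C\ve\bigr)<T .
\]

Conversely, let $(t',r'\omega')$ be a singular point in the closure of the past of $(\T_\ve(x),x)$, and put $\rho=hr'$. Then $ht'=\rho+O(h)$, and $\rho\ge\tau_*(\th')^2-C\ve$ by Theorem~\ref{geo}(ii). The speed bound gives
\[
h\T_\ve(x)\ge\rho+|\bar x-\rho\omega'|-C\ve .
\]
The function $\rho\mapsto\rho+|\bar x-\rho\omega'|$ is nondecreasing and $2$-Lipschitz. So the right side is at least $\T_0(\bar x)-C\ve$.

\smallskip
(ii) \textit{The upper bounds.} The first has been proved. For the second, let $t\ge T_\ve/2\ge2t_1$. Outside the part of $\{-M\le q\le3Q\}$ where $\mu\le c$, we have $|\na^2u|\le Ch$. This suffices, because $\T_\ve(x)\le C/h$.

At a point where $\mu\le c$, \eqref{jets} gives $|\na^2u|\le Ch/\mu$. Follow $L$ to the future from this point. Since $L\mu\le-c$ and $\mu>0$ in $\Omega$, the curve reaches $\p\Omega$ within parameter length $C\mu$. Its Cartesian length is at most $C\mu/h$. As $\T_\ve$ is $2$-Lipschitz, $\T_\ve(x)-t\le C\mu/h$.

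\smallskip
(iii) \textit{The lower bound at a singular point $P$.} The other assertions of (iii) have been proved. Follow $-L$ from $(t',x_P)$, where $t'<t_P$ is close to $t_P$. This curve lies in $I^-(P)$. Down to time $t_P/2\ge2t_1$, the coordinates $z$ and $\th$ change by $O(\ve)$ along it, and $Lt$ is comparable to $1/h$.

At $P$ we have $F_2\ge c_*$. So along the curve
\[
|H_{ss}|=\frac{|\p_q^2F|}{\phi_z+\kappa F_2}+O(\ve)\ge c,\qquad\mu\le\mu(t',x_P)+Ch(t'-t).
\]
Insert this into $|\p_t^2u|=h\tau^{-1}|H_{ss}|/\mu$ and let $t'\uparrow t_P$.

\smallskip
(iv) \textit{The lifespan.} We have $\min\T_0=\tau_0^2$, attained on the circle $|\bar x|=\tau_0^2$. Also $\T_\ve(x)\ge|x|-M$ everywhere. By (i), $\T_\ve$ attains its minimum in $|x|\le b/h$, and $h\min\T_\ve=\tau_0^2+O(\ve)$.

If $P$ is a lowest point of $\p\Omega$, then $\overline{I^-(P)}\cap\p\Omega=\{P\}$, so $P$ is singular. Every smooth solution of \eqref{eq} on a slab agrees with $u$ for $t<t_P$. Hence $T_\ve=\min\T_\ve$. The two-sided rate follows from (ii) and (iii). \qed

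\end{document}
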